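\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathpazo}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\aco}{\overline{\mathrm{aco}}\,}
\newcommand{\opnorm}[1]{|\mkern-1.5mu|\mkern-1.5mu| #1 |\mkern-1.5mu|\mkern-1.5mu|}

\begin{document}

\title[Coarsely universal spaces with separable duals]{Coarsely universal Banach spaces with~separable iterated duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It was shown by Kalton that, if $c_0$ embeds coarsely or uniformly into a Banach space, then some iterated dual of that space is non-separable. We prove that the order of this dual cannot be bounded. For every $n$, there is a dual Banach space with separable $n$-th dual into which every separable metric space embeds by a mapping that is both a coarse Lipschitz and a uniform embedding. In particular, $c_0$ embeds coarsely into a separable dual space. This answers questions of Braga, Lancien, Petitjean and Proch\'azka. We also find the optimal distortion for $c_0$: it is $2$ for separable dual spaces and $2\lfloor n/2 \rfloor + 1$ for spaces with separable $n$-th dual. The proof uses interpolation, as in Kurka's amalgamation technique.
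\end{abstract}
\maketitle

\section{Introduction and the main results}

Let $f$ be a mapping from a metric space $(M,d)$ into a Banach space $X$. We call $f$ a \emph{coarse embedding} if $\Vert f(u)-f(v) \Vert$ lies between two non-decreasing functions of $d(u,v)$ which tend to infinity. We call it a \emph{uniform embedding} if it is injective and both $f$ and $f^{-1}$ are uniformly continuous. It is a \emph{coarse Lipschitz embedding with distortion at most $D$} if there are $A>0$ and $B \geq 0$ such that
$$ A\,d(u,v) - B \leq \Vert f(u)-f(v) \Vert \leq AD\,d(u,v) + B, \quad u,v \in M. $$

This paper asks how small a Banach space can be if every separable metric space embeds into it in one of these senses. We measure the size of $X$ by the separability of its iterated duals $X^{(n)}$. For background, see \cite{benlin} and \cite{baulan}.

In 1974, I.~Aharoni \cite{aharoni} proved that every separable metric space admits a bi-Lipschitz embedding into $c_0$. So the whole question is about embeddings of $c_0$. By differentiability of Lipschitz mappings, $c_0$ has no bi-Lipschitz embedding into a space with the Radon--Nikod\'ym property, and hence none into a separable dual (see \cite[Chapter~7]{benlin}).

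For the weaker embeddings, this argument is not available. In fact, N.~J.~Kalton \cite{kalton1} embedded $c_0$ coarsely and uniformly into a space with the Schur property. Later, he found the following obstruction, which excludes all reflexive spaces.

\begin{theorem}[\cite{kalton2}] \label{thmkalton}
If $c_0$ embeds coarsely or uniformly into a Banach space $X$, then $X^{(n)}$ is non-separable for some $n$.
\end{theorem}

The order $n$ obtained in the proof depends on the embedding. This leads to two problems, which were studied by B.~M.~Braga, G.~Lancien, C.~Petitjean and A.~Proch\'azka \cite{blpp}:
\begin{itemize}
\item Does $c_0$ embed coarsely, or coarse Lipschitz, into a separable dual space?
\item Does Theorem~\ref{thmkalton} hold with an $n$ independent of $X$?
\end{itemize}
They showed that the interlaced graphs, which serve as test spaces in Kalton's proof, embed into a separable dual with uniformly bounded distortion. In the opposite direction, they proved that a coarse Lipschitz embedding of $c_0$ into a separable dual cannot have distortion less than $3/2$, and that a coarse one cannot be weak-to-weak$^*$ sequentially continuous. These are the closest earlier results known to us.

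We answer the first question positively and the second one negatively.

\begin{theorem} \label{thmmain}
For every $n \in \N$, there is a dual Banach space $X$ with $X^{(n)}$ separable such that every separable metric space admits a mapping into $X$ which is both a coarse Lipschitz embedding and a uniform embedding.
\end{theorem}

This follows from a sharp quantitative result. By a \emph{gauge} we mean a non-decreasing function $\varrho : [0,\infty) \to [0,1]$ such that $\varrho(t) \to 0$ and $\varrho(t)/t \to \infty$ as $t \to 0+$. An example is $\min\{1,\sqrt{t}\}$.

\begin{theorem} \label{thmsharp}
Let a class $\mathcal{P}$ and a number $D$ be given in one of the following ways:
\begin{itemize}
\item $\mathcal{P}$ is the class of separable dual spaces and $D=2$,
\item $\mathcal{P}$ is the class of spaces with separable $n$-th dual, where $n \in \N$, and $D = 2\lfloor n/2 \rfloor + 1$.
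\end{itemize}

{\rm (a)} For every $\varepsilon>0$ and every gauge $\varrho$, there are $X \in \mathcal{P}$ and $f : c_0 \to X$ such that, for all $u,v \in c_0$,
\begin{equation} \label{main}
\Vert u-v \Vert \leq \Vert f(u)-f(v) \Vert \leq (D+\varepsilon) \Vert u-v \Vert + \varrho(\Vert u-v \Vert).
\end{equation}

{\rm (b)} There is no coarse Lipschitz embedding of $c_0$ with distortion less than $D$ into a member of $\mathcal{P}$.
\end{theorem}

Let us add a few comments on these statements and their proofs.

(I) By Theorem~\ref{thmkalton}, no single space $X$ works in Theorem~\ref{thmmain} for all $n$. Except in the trivial case $n=1$, the term $\varrho$ in \eqref{main} cannot be removed, since $f$ would then be a bi-Lipschitz embedding into a separable dual.

(II) Our use of interpolation follows the work of O.~Kurka \cite{kurka} on linear isometric universality. He places the given spaces on the branches of a tree and takes the supremum of their norms, following B.~Bossard. He then applies the interpolation of W.~J.~Davis, T.~Figiel, W.~B.~Johnson and A.~Pe\l czy\'nski \cite{dfjp} to the convex hull of a weakly compact subset of the tree space. The result is a reflexive space in which the geometry of the branches is preserved. We use the same interpolation for a non-linear copy of a ball of $c_0$, in a space which can be viewed as a tree space. This copy cannot be relatively weakly compact. The new point is that its weak$^*$ closure in the bidual lies in another tree space, and that this can be repeated a prescribed number of times.

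(III) Three further ideas are borrowed. The mapping in Proposition~\ref{propdual} is modelled on the retraction of $\ell_\infty$ onto $c_0$ due to J.~Lindenstrauss \cite{lindenstrauss}. Embeddings of balls are glued along a logarithmic spiral, as in the work of S.~Ostrovska and M.~I.~Ostrovskii \cite{ostost}. The proof of (b) is the counting argument of \cite{kalton2} and \cite{blpp}, with test vectors chosen so as to match the constants in (a).

(IV) By a theorem of N.~J.~Kalton and G.~Lancien \cite{kallan}, Aharoni's embedding can have distortion $2$. So the optimal constant for all separable metric spaces lies between $D$ and $2D$. We do not determine its value.

\section{Preliminaries}

All Banach spaces are real. If $X^{(n)}$ is separable, then so are $X$ and all its duals of lower order. The $n$-th dual of a subspace of $X$ is a subspace or a quotient of $X^{(n)}$, and the dual of an $\ell_2$-sum is the $\ell_2$-sum of the duals. Hence separability of the $n$-th dual passes to subspaces and to countable $\ell_2$-sums.

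For $u \in c_0$, we put
$$ a_u(n) = \sup_{m \geq n} |u_m|, \quad n \in \N. $$
Note that $|a_u(n)-a_v(n)| \leq \Vert u-v \Vert$.

The norm closed absolutely convex hull of a set $A$ is denoted by $\aco A$. For a bounded subset $A$ of a Banach space $E$, we denote by $\widetilde{A}$ its weak$^*$ closure in $E^{**}$.

The next lemma is classical. The same integral representation is used in \cite[Proposition~3.5]{kurka}.

\begin{lemma} \label{hull}
If a subset $K$ of a dual space is weak$\,^*$ compact and norm separable, then $\aco K$ is weak$\,^*$ compact.
\end{lemma}

\begin{proof}
We may assume that $K=-K$. Every point $x^*$ of the weak$^*$ closed convex hull of $K$ is the barycentre of a Radon probability measure $\mu$ on $(K,w^*)$. Closed balls are weak$^*$ closed and $K$ is norm separable, so every norm open subset of $K$ is weak$^*$ Borel. Therefore, the identity on $K$ is Bochner integrable with respect to $\mu$. Its integral is $x^*$, and it belongs to the norm closed convex hull of $K$.
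\end{proof}

The following notion will replace relative weak compactness.

\begin{definition}
A bounded subset $A$ of a Banach space $E$ is \emph{$0$-small} if its closed linear span has separable dual. It is \emph{$(j+1)$-small} if it is $0$-small and $\widetilde{A}$ is a $j$-small subset of $E^{**}$.
\end{definition}

\begin{fact} \label{factsmall}
Let $A \subset E$ be $j$-small. Then the following sets are also $j$-small:

{\rm (i)} every subset of $A$,

{\rm (ii)} the image of $A$ under an isomorphic embedding $J : E \to F$,

{\rm (iii)} the set $\aco A$.
\end{fact}

\begin{proof}
All three assertions are clear for $j=0$, and we continue by induction. The step is immediate for (i). For (ii), note that $J^{**}$ is an isomorphic embedding which maps $\widetilde{A}$ onto the weak$^*$ closure of $JA$. For (iii), let $A$ be $(j+1)$-small. Then $\widetilde{A}$ is $j$-small, and in particular norm separable. By Lemma~\ref{hull}, the set $\aco \widetilde{A}$ contains the weak$^*$ closure of $\aco A$. It remains to use the induction hypothesis and (i).
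\end{proof}

\section{The tree space construction}

The goal of this section is to embed balls of $c_0$ onto small sets. We prove the following result.

\begin{proposition} \label{proptree}
Let $r \in \N$, $R>0$ and $\varepsilon>0$. Then there are a Banach space $E$ and a mapping $\varphi : RB_{c_0} \to E$ such that $\varphi(0)=0$, the range of $\varphi$ is $r$-small and
$$ \Vert u-v \Vert \leq \Vert \varphi(u)-\varphi(v) \Vert \leq (2r+1+\varepsilon) \Vert u-v \Vert, \quad u,v \in RB_{c_0}. $$
\end{proposition}

Until the proposition is proved, we write $D=2r+1$ and fix $q \in (0,1)$ with $D/q \leq D+\varepsilon$.

\begin{definition} \label{def:L}
The numbers $R, Rq, Rq^2, \dots$ will be called \emph{scales}. Let $\Gamma$ be the set of all triples $\gamma = (\delta,c,\sigma)$, where $\delta$ is a scale, $c \in \{0,\delta,2\delta,\dots\} \cap [0,R]$ and $\sigma \in \{-1,1\}$.

For $0 \leq j \leq r$, consider the compact interval of ordinals
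$$ I_j = \{ 1, 2, \dots, \omega, \omega+1, \dots, \omega+j \} $$
with the order topology. We put $n^+ = n+1$ if $n$ is finite and $n^+=n$ otherwise. The mapping $n \mapsto n^+$ is continuous on $I_j$. Let
$$ L_j = \big\{ (\gamma,i,n_0,\dots,n_r) \in \Gamma \times \N \times I_j^{r+1} : i \leq n_0 \leq \dots \leq n_r \big\}, $$
where $\Gamma$ and $\N$ are discrete. Finally, let $E_j = C_0(L_j)$.
\end{definition}

The space $L_j$ is countable and locally compact, since the points with given $\gamma$ and $i$ form a compact open set. Thus $E_j^* = \ell_1(L_j)$ and $E_j^{**} = \ell_\infty(L_j)$. On bounded subsets of $E_j^{**}$, the weak$^*$ topology is the topology of pointwise convergence.

\begin{remark}
Deleting the entries equal to $\omega$ identifies $L_0$ with a tree of finite sequences. Let $e_\eta$ be the indicator of the set of all extensions of a node $\eta$. These functions span a dense subspace of $E_0$, and
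$$ \Big\Vert \sum_{\eta} \xi(\eta) e_\eta \Big\Vert = \sup_{\nu} \Big| \sum_{\eta \subset \nu} \xi(\eta) \Big|. $$
So $E_0$ is the tree space from \cite[Definition~3.1]{kurka}, except that the branches are finite. Each branch carries the summing basis. In $L_j$, the end of a sequence is additionally labelled by infinite ordinals.
\end{remark}

\begin{definition} \label{def:g}
Let $0 \leq j \leq r$, $x \in RB_{\ell_\infty}$ and $a : I_j \to [0,R]$. For $\lambda = (\gamma,i,n_0,\dots,n_r) \in L_j$ with $\gamma = (\delta,c,\sigma)$, we denote
$$ t_k = \big( 2(r-k)+1 \big) \delta, \quad k=0,\dots,r, $$
and define $g_{x,a}(\lambda)$ as the positive part of the least of the numbers
\begin{equation} \label{terms}
\delta, \quad \sigma x_i - c, \quad \delta + a(n_k) - t_k, \quad \delta + t_k - a(n_k^+), \qquad k=0,\dots,r.
\end{equation}

We say that $a$ is \emph{admissible} if it is non-increasing, continuous and $a(\omega+j)=0$. We put
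$$ \Phi_j = \big\{ g_{x,a} : x \in RB_{\ell_\infty}, \; a : I_j \to [0,R] \textrm{ is admissible} \big\}. $$
\end{definition}

Roughly speaking, $g_{x,a}(\lambda)$ records the coordinate $x_i$ only if $a$ passes through each of $r+1$ levels at or after the position $i$.

\begin{lemma} \label{inE}
For $0 \leq j \leq r$, the set $\Phi_j$ is a bounded subset of $E_j$.
\end{lemma}

\begin{proof}
Let $a$ be admissible. The function $g_{x,a}$ is continuous and has values in $[0,R]$. We need to show that it vanishes at infinity.

Given $\eta>0$, choose $i_0 \in \N$ with $a(i_0) \leq a(\omega)+\eta$. Suppose that $g_{x,a}(\lambda)>\eta$, so that all numbers in \eqref{terms} exceed $\eta$. In particular, $\delta>\eta$, which leaves finitely many possibilities for $\gamma$. It is therefore enough to prove that $i<i_0$.

Assume that $i \geq i_0$, and put $m_k = \max\{n_k,\omega\}$. Since $n_k \geq i_0$, we have
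$$ a(n_k) - \eta \leq a(m_k) \leq a(n_k^+). $$
It follows that
$$ t_k - \delta < a(m_k) < t_k + \delta, \quad k=0,\dots,r. $$
The intervals $(t_k-\delta,t_k+\delta)$ are pairwise disjoint subsets of $(0,\infty)$. Hence $a$ attains $r+1$ different positive values on $\{\omega,\dots,\omega+j\}$. This is impossible, because $a(\omega+j)=0$ and $j \leq r$.
\end{proof}

\begin{lemma} \label{closure}
For $0 \leq j<r$, there is a linear isometric embedding $J : E_{j+1} \to E_j^{**}$ such that $\widetilde{\Phi_j} \subset J\Phi_{j+1}$.
\end{lemma}

\begin{proof}
Let $\iota$ be the increasing bijection of $I_j$ onto $I_{j+1} \setminus \{\omega\}$. It fixes the finite numbers, sends $\omega+l$ to $\omega+l+1$ and satisfies $\iota(n^+) = \iota(n)^+$. Applying it to the entries $n_0,\dots,n_r$, we obtain a mapping $\iota : L_j \to L_{j+1}$. Its range is dense, as a point of $L_{j+1}$ is approximated by replacing all entries equal to $\omega$ with one large natural number. So the formula $Jz = z \circ \iota$ defines an isometric embedding of $E_{j+1}$ into $\ell_\infty(L_j)$.

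Let $z \in \widetilde{\Phi_j}$ be the pointwise limit of a net $g_{x^\alpha,a^\alpha}$ in $\Phi_j$. Passing to a subnet, we may assume that $x^\alpha \to x$ and $a^\alpha \to b$ pointwise. Then $z = g_{x,b}$. The function $b$ is non-increasing and $b(\omega+j)=0$, but it may be discontinuous at $\omega$. We define $a : I_{j+1} \to [0,R]$ by
$$ a \circ \iota = b, \quad a(\omega) = \lim_{n \to \infty} b(n). $$
This function is admissible, and $z = Jg_{x,a}$.
\end{proof}

\begin{lemma} \label{phismall}
The set $\Phi_0$ is $r$-small.
\end{lemma}

\begin{proof}
Each $\Phi_j$ is $0$-small by Lemma~\ref{inE}, since $E_j^*$ is separable. By Lemma~\ref{closure} and Fact~\ref{factsmall}, a downward induction shows that $\Phi_j$ is $(r-j)$-small for $j = r, r-1, \dots, 0$.
\end{proof}

For $u \in RB_{c_0}$, we extend $a_u$ to an admissible function on $I_0$ by $a_u(\omega)=0$, and we put
$$ \varphi(u) = g_{u,a_u} \in \Phi_0, \qquad \varphi_\lambda(u) = \varphi(u)(\lambda), \quad \lambda \in L_0. $$
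All numbers in \eqref{terms} are $1$-Lipschitz functions of $u$, so each $\varphi_\lambda$ is $1$-Lipschitz. Moreover,
\begin{equation} \label{vanish}
\sigma u_i \leq c \quad \Rightarrow \quad \varphi_\lambda(u) = 0.
\end{equation}
In particular, $\varphi(0)=0$.

\begin{lemma} \label{peak}
Let $u \in RB_{c_0}$, $\gamma = (\delta,c,\sigma) \in \Gamma$ and $i \in \N$ satisfy
$$ \sigma u_i \geq \max \{ D\delta, c+\delta \}. $$
Then $\varphi_\lambda(u) = \delta$ for some $\lambda = (\gamma,i,n_0,\dots,n_r) \in L_0$.
\end{lemma}

\begin{proof}
We have $|u_i| \geq t_0 > \dots > t_r > 0$. Let $n_k$ be the largest $n$ with $|u_n| \geq t_k$. Then $i \leq n_0 \leq \dots \leq n_r$ and $a_u(n_k) \geq t_k \geq a_u(n_k+1)$. So all numbers in \eqref{terms} are at least $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proptree}]
Let us call two points of $L_0$ \emph{opposite} if they have the same index $i$ and different signs $\sigma$. We consider the equivalent norm
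$$ |z| = \max \Big\{ \Vert z \Vert_\infty, \; \sup \big\{ |z(\lambda)-z(\lambda')| : \lambda, \lambda' \textrm{ are opposite} \big\} \Big\} $$
on $E_0$. We claim that
\begin{equation} \label{bilip}
\frac{q}{D} \Vert u-v \Vert \leq |\varphi(u)-\varphi(v)| \leq \Vert u-v \Vert, \quad u,v \in RB_{c_0}.
\end{equation}

Let $\lambda$ and $\lambda'$ be opposite. By \eqref{vanish}, one of the functions $\varphi_\lambda$, $\varphi_{\lambda'}$ vanishes where $u_i \geq 0$ and the other one where $u_i \leq 0$. So their difference is $1$-Lipschitz on both halves of the ball. Splitting a line segment at its point with $u_i=0$, we see that it is $1$-Lipschitz on the whole ball. This proves the upper estimate.

For the lower one, let $d = \Vert u-v \Vert > 0$ and choose $i$ with $|u_i-v_i| = d$. Note that, for every $t \in (0,R]$, there is a scale in $[qt,t]$. We distinguish two cases.

Assume that $u_iv_i \geq 0$. Exchanging $u$ and $v$ if necessary, we find a sign $\sigma$ with $\sigma v_i \geq 0$ and $\sigma u_i = \sigma v_i + d$. Let $\delta$ be a scale in $[qd/D,d/D]$, and let $c$ be the least multiple of $\delta$ with $c \geq \sigma v_i$. Then $\sigma u_i \geq d \geq D\delta$ and
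$$ c+\delta \leq \sigma v_i + 2\delta \leq \sigma u_i \leq R, $$
as $D \geq 3$. By Lemma~\ref{peak} and \eqref{vanish}, there is a $\lambda$ with $\varphi_\lambda(u) = \delta$ and $\varphi_\lambda(v) = 0$. Hence $|\varphi(u)-\varphi(v)| \geq qd/D$.

Assume that $u_iv_i<0$, say $u_i>0>v_i$. Choose scales $\delta \in [qu_i/D,u_i/D]$ and $\delta' \in [q|v_i|/D,|v_i|/D]$. We apply Lemma~\ref{peak} to $u$ with $\gamma = (\delta,0,1)$ and to $v$ with $\gamma = (\delta',0,-1)$. We obtain opposite points $\lambda, \lambda'$ such that $\varphi_\lambda - \varphi_{\lambda'}$ has the value $\delta$ at $u$ and the value $-\delta'$ at $v$. Hence $|\varphi(u)-\varphi(v)| \geq \delta+\delta' \geq qd/D$.

So \eqref{bilip} holds, and we let $E$ be $E_0$ with the norm $(D/q)|\cdot|$. The range of $\varphi$ is $r$-small by Lemma~\ref{phismall} and Fact~\ref{factsmall}.
\end{proof}

For separable dual spaces, only one weak$^*$ closure has to be controlled. In this case, a simpler mapping gives a better constant.

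\begin{proposition} \label{propdual}
For every $R>0$, there is a mapping $\varphi : RB_{c_0} \to \ell_\infty(\N^2)$ such that $\varphi(0)=0$, the weak$\,^*$ closure of the range of $\varphi$ is norm separable and
$$ \Vert u-v \Vert \leq \Vert \varphi(u)-\varphi(v) \Vert \leq 2 \Vert u-v \Vert, \quad u,v \in RB_{c_0}. $$
\end{proposition}

\begin{proof}
For $t \in \mathbb{R}$ and $b \geq 0$, let $h(t,b) = \mathrm{sgn}(t) \max\{|t|-b,0\}$. This function is $1$-Lipschitz in each variable, and
$$ h(t,b) = h\big( h(t,\beta), b-\beta \big), \quad 0 \leq \beta \leq b. $$
We define
$$ \varphi(u)(i,n) = h\big( u_i, a_u(n) \big). $$
Then $\varphi$ is $2$-Lipschitz. The lower estimate holds because $\varphi(u)(i,n) \to u_i$ as $n \to \infty$.

Let $z$ be the pointwise limit of a net $\varphi(u^\alpha)$. We may assume that $u^\alpha \to x$ and $a_{u^\alpha} \to b$ pointwise. The sequence $b$ is non-increasing and $|x_i| \leq b(i)$. Put
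$$ \beta = \lim_{n \to \infty} b(n), \quad y_i = h(x_i,\beta), \quad e_n = b(n)-\beta. $$
Then $|y_i| \leq e_i$, so both $y$ and $e$ belong to $c_0$. Moreover,
$$ z(i,n) = h\big( x_i,b(n) \big) = h(y_i,e_n). $$
Thus the weak$^*$ closure of the range is contained in a Lipschitz image of a subset of $c_0 \times c_0$.
\end{proof}

\section{The interpolation method}

We now turn a small set into a space with separable duals. We use the method of \cite{dfjp}, with weights chosen so that distances within the set change very little.

\begin{definition} \label{def:Delta}
Let $\varrho$ be a gauge. For $m \in \N$, we fix $\tau_m>0$ such that $\varrho(t) \geq 2^m t$ whenever $0 \leq t \leq \tau_m$. We put $w_0=0$ and $w_m = 2/\tau_m$.

Let $W$ be a bounded, closed and absolutely convex subset of a Banach space $E$. For $m \geq 0$, let $\Vert \cdot \Vert_m$ be the equivalent norm on $E$ whose unit ball is the closure of $w_mW + B_E$. We define
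$$ \opnorm{x} = \Big( \sum_{m=0}^\infty \Vert x \Vert_m^2 \Big)^{1/2}, \qquad \Delta(E,W) = \{ x \in E : \opnorm{x} < \infty \}. $$
\end{definition}

We identify $(\Delta(E,W), \opnorm{\cdot})$ with the \emph{diagonal} of the $\ell_2$-sum of the spaces $(E,\Vert \cdot \Vert_m)$, that is, with the closed subspace of all constant sequences.

\begin{lemma} \label{distances}
For every $x \in 2W$, we have
$$ \Vert x \Vert \leq \opnorm{x} \leq \Vert x \Vert + \varrho(\Vert x \Vert). $$
\end{lemma}

\begin{proof}
We have $\Vert x \Vert_0 = \Vert x \Vert$. For $m \geq 1$, let $s = \min\{\Vert x \Vert, \tau_m\}$. Since $x \in \tau_m w_m W$, we obtain
$$ \Vert x \Vert_m \leq s \leq 2^{-m} \varrho(s) \leq 2^{-m} \varrho(\Vert x \Vert). $$
It remains to sum over $m$.
\end{proof}

\begin{lemma} \label{duals}
{\rm (1)} If $W$ is $j$-small, then the $(2j+1)$-th dual of $\Delta(E,W)$ is separable.

{\rm (2)} If $E$ is a dual space and $W$ is weak$\,^*$ compact and norm separable, then $\Delta(E,W)$ is a separable dual space.
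\end{lemma}

\begin{proof}
Let $F$ be the closed linear span of $W$. The distance from $F$ is at most $1$ on the unit ball of $\Vert \cdot \Vert_m$, and so $\mathrm{dist}(x,F) \leq \Vert x \Vert_m$ for every $m$. Hence $\Delta(E,W) \subset F$. It follows that $\Delta(E,W)$ is a subspace of an $\ell_2$-sum of spaces isomorphic to $F$. This proves (1) for $j=0$, as well as the separability in (2).

We prove (1) by induction. Let $W$ be $(j+1)$-small. By Goldstine's theorem, the bidual of $(E,\Vert \cdot \Vert_m)$ is $E^{**}$ with the unit ball $w_m\widetilde{W} + B_{E^{**}}$. The bidual of $\Delta(E,W)$ is the weak$^*$ closure of the diagonal in the $\ell_2$-sum of these biduals. The equations $z_m=z_0$ define a weak$^*$ closed set, so this closure consists of constant sequences. In other words, $\Delta(E,W)^{**}$ is isometric to a subspace of $\Delta(E^{**},\widetilde{W})$. As $\widetilde{W}$ is $j$-small, the latter space has separable $(2j+1)$-th dual. So $\Delta(E,W)$ has separable $(2j+3)$-th dual.

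In (2), the sets $w_mW+B_E$ are weak$^*$ compact. Thus each $\Vert \cdot \Vert_m$ is dual to an equivalent norm on the predual of $E$. The $\ell_2$-sum of the spaces $(E,\Vert \cdot \Vert_m)$ is therefore a dual space, and its diagonal is weak$^*$ closed.
\end{proof}

\begin{proposition} \label{balls}
Let $\mathcal{P}$ and $D$ be as in Theorem~\ref{thmsharp}. Let $R>0$, $\varepsilon>0$ and let $\varrho$ be a gauge. Then there are $X \in \mathcal{P}$ and $f : RB_{c_0} \to X$ such that $f(0)=0$ and \eqref{main} holds for all $u,v \in RB_{c_0}$.
\end{proposition}

\begin{proof}
For the class of spaces with separable first dual, we take $X=c_0$. For the class of spaces with separable $n$-th dual, where $n \geq 2$, let $E$ and $\varphi$ be given by Proposition~\ref{proptree} with $r = \lfloor n/2 \rfloor$. The set $W = \aco \varphi(RB_{c_0})$ is $r$-small by Fact~\ref{factsmall}, and $n \leq 2r+1$.

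For the class of separable duals, let $E = \ell_\infty(\N^2)$ and let $\varphi$ be given by Proposition~\ref{propdual}. We put $W = \aco K$, where $K$ is the weak$^*$ closure of the range of $\varphi$. This set is norm separable, and it is weak$^*$ compact by Lemma~\ref{hull}.

In both cases, let $X = \Delta(E,W)$ be formed with the gauge $t \mapsto \varrho(t/(D+\varepsilon))$. Then $X \in \mathcal{P}$ by Lemma~\ref{duals}. Since $\varphi(u)-\varphi(v) \in 2W$, Lemma~\ref{distances} shows that $\varphi$, considered as a mapping into $X$, satisfies \eqref{main}.
\end{proof}

\section{Embeddings of the whole space}

It remains to glue the embeddings of balls together. To keep the constant, we pass from one embedding to the next one very slowly.

\begin{proof}[Proof of Theorem~\ref{thmsharp}, Part 1. (Existence.)]
Choose $\kappa>0$ so small that the number $D' = D+\kappa$ satisfies
\begin{equation} \label{kappa}
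\kappa D' \leq \frac{1}{2} \quad \textrm{and} \quad \frac{(1+\kappa)D'}{1-\kappa D'} \leq D+\varepsilon.
\end{equation}
For $k=0,1,2,\dots$ and $\theta \geq 0$, let
$$ \chi_k(\theta) = \begin{cases} \cos(\theta - k\pi/2), & |\theta - k\pi/2| \leq \pi/2, \\ 0, & \textrm{otherwise}. \end{cases} $$
The curve $\theta \mapsto (\chi_k(\theta))_{k \geq 0}$ runs through consecutive quarter circles in the unit sphere of $\ell_2$ with unit speed. In particular, it is $1$-Lipschitz.

We put $\theta_u = \kappa \log(1+\Vert u \Vert)$ and define $R_k$ by $\kappa \log(1+R_k) = (k+1)\pi/2$. Let $X_k \in \mathcal{P}$ and $f_k : R_kB_{c_0} \to X_k$ be given by Proposition~\ref{balls} for the number $\kappa$ and the gauge $\varrho/2$. We extend $f_k$ by zero outside its domain. Then
\begin{equation} \label{growth}
\Vert f_k(v) \Vert \leq D'(1+\Vert v \Vert), \quad v \in c_0.
\end{equation}
The $\ell_2$-sum $X$ of the spaces $X_k$ belongs to $\mathcal{P}$. We define $f : c_0 \to X$ by
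$$ f(u) = \big( \chi_k(\theta_u) f_k(u) \big)_{k \geq 0}. $$

Let $\Vert v \Vert \leq \Vert u \Vert$ and $d = \Vert u-v \Vert$. We write $f(u)-f(v) = y+z$, where
$$ y_k = \chi_k(\theta_u) \big( f_k(u)-f_k(v) \big), \quad z_k = \big( \chi_k(\theta_u)-\chi_k(\theta_v) \big) f_k(v). $$
If $\chi_k(\theta_u) \neq 0$, then both $u$ and $v$ belong to $R_kB_{c_0}$. Since $\sum_k \chi_k(\theta_u)^2 = 1$, we obtain
$$ d \leq \Vert y \Vert \leq D'd + \varrho(d)/2. $$
Further, $0 \leq \theta_u - \theta_v \leq \kappa d/(1+\Vert v \Vert)$, and so $\Vert z \Vert \leq \kappa D'd$ by \eqref{growth}. Altogether,
$$ (1-\kappa D')\,d \leq \Vert f(u)-f(v) \Vert \leq (1+\kappa)D'd + \varrho(d)/2. $$
By \eqref{kappa}, the mapping $f/(1-\kappa D')$ satisfies \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
By Theorem~\ref{thmsharp}(a), there are a space $Y$ with $Y^{(n+2)}$ separable and a mapping $f : c_0 \to Y$ which satisfies \eqref{main}. The space $X = Y^{**}$ is a dual space with separable $n$-th dual.

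If $M$ is a separable metric space, then \cite{aharoni} provides $g : M \to c_0$ and $C \geq 1$ with $d(u,v) \leq \Vert g(u)-g(v) \Vert \leq C\,d(u,v)$. Since $\varrho$ is bounded, $f \circ g$ is a coarse Lipschitz embedding. Since $\varrho(t) \to 0$ as $t \to 0$, it is also a uniform embedding.
\end{proof}

\section{Lower estimates of the distortion}

Let $f : c_0 \to X$ be a coarse Lipschitz embedding with distortion at most $C$, and let $\varepsilon>0$. Replacing $f$ with $u \mapsto f(tu)/(tA)$ for a large $t$, we may assume that
\begin{equation} \label{normalized}
\Vert u-v \Vert - \varepsilon \leq \Vert f(u)-f(v) \Vert \leq C \Vert u-v \Vert + \varepsilon, \quad u,v \in c_0.
\end{equation}
Throughout this section, limits are taken along a fixed free ultrafilter on $\N$. We denote by $e_i$ the unit vectors of $c_0$. For $s \in \{-1,1\}^{\N}$, we write $s|m = \sum_{i \leq m} s_ie_i$.

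\begin{proof}[Proof of Theorem~\ref{thmsharp}, Part 2. (Optimality for separable duals.)]
Suppose that $X$ is a separable dual space. For $s \in \{-1,1\}^{\N}$, let $x_s$ be the weak$^*$ limit of $f(s|m)$. There are uncountably many sequences $s$, so $\Vert x_s-x_{s'} \Vert < \varepsilon$ for some $s \neq s'$. We may assume that $s_i=1$ and $s'_i=-1$ for some $i$.

For $m \geq i$, we have $\Vert 2e_i - s|m \Vert = \Vert -2e_i - s'|m \Vert = 1$. By the weak$^*$ lower semicontinuity of the norm,
$$ \Vert f(2e_i) - x_s \Vert \leq C+\varepsilon, \quad \Vert f(-2e_i) - x_{s'} \Vert \leq C+\varepsilon. $$
Therefore, $4-\varepsilon \leq \Vert f(2e_i)-f(-2e_i) \Vert \leq 2C+3\varepsilon$. As $\varepsilon$ was arbitrary, $C \geq 2$.
\end{proof}

For higher duals, we need the iterated limits from \cite{kalton2}. Given a bounded mapping $F : \N^r \to X$, let $\partial F : \N^{r-1} \to X^{**}$ be its weak$^*$ limit in the last variable. After $r$ steps, we arrive at a point $\partial^r F \in X^{(2r)}$ which depends linearly on $F$.

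\begin{lemma}[\cite{kalton2}] \label{iterated}
If $F : \N^r \to X$ is bounded and $G : \N^r \to B_{X^*}$, then
$$ \lim_{m_1} \lim_{n_1} \dots \lim_{m_r} \lim_{n_r} \big\langle G(n_1,\dots,n_r), F(m_1,\dots,m_r) \big\rangle \leq \Vert \partial^r F \Vert. $$
\end{lemma}

\begin{proof}
This is trivial for $r=0$. For $r \geq 1$, let $G' : \N^{r-1} \to B_{X^*}$ be the weak$^*$ limit of $G$ in the last variable. The two innermost limits give
$$ \big\langle G'(n_1,\dots,n_{r-1}), \partial F(m_1,\dots,m_{r-1}) \big\rangle, $$
where $G'$ is considered as a mapping into $B_{X^{***}}$. We apply the induction hypothesis to $\partial F$ and $G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmsharp}, Part 3. (Optimality for higher duals.)]
We have to show that $C \geq 2r+1$ if $X^{(2r)}$ is separable. This is clear for $r=0$, so let $r \geq 1$. For $s \in \{-1,1\}^{\N}$ and $\bar m = (m_1,\dots,m_r) \in \N^r$, put
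$$ y_s(\bar m) = 2 \sum_{k=1}^r s|m_k, \qquad F_s(\bar m) = f(y_s(\bar m)). $$
By the separability of $X^{(2r)}$, there are $s \neq s'$ with $\Vert \partial^r (F_s - F_{s'}) \Vert < \varepsilon$. We fix an $i$ with $s_i \neq s'_i$. For $\bar n \in \N^r$, we put
$$ z_s(\bar n) = 2s_ie_i + 2 \sum_{k=1}^{r-1} s|n_k + s|n_r, $$
and we define $z_{s'}(\bar n)$ in the same way. Let $G(\bar n) \in B_{X^*}$ be a norming functional of $f(z_s(\bar n)) - f(z_{s'}(\bar n))$.

Assume that $i < m_1 < n_1 < \dots < m_r < n_r$. Up to the signs $s_l$, the $l$-th coordinates of $y_s(\bar m)$ and $z_s(\bar n)$ are as follows:
$$ \begin{array}{l|c|c}
 & y_s(\bar m) & z_s(\bar n) \\ \hline
l = i & 2r & 2r+1 \\
l \leq m_1, \; l \neq i & 2r & 2r-1 \\
m_k < l \leq n_k & 2(r-k) & 2(r-k)+1 \\
n_k < l \leq m_{k+1} & 2(r-k) & 2(r-k)-1 \\
l > n_r & 0 & 0
\end{array} $$
Thus $\Vert y_s(\bar m) - z_s(\bar n) \Vert = 1$, and the same holds for $s'$. On the other hand, the $i$-th coordinate shows that $\Vert z_s(\bar n) - z_{s'}(\bar n) \Vert \geq 2(2r+1)$. By \eqref{normalized},
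$$ \big\langle G(\bar n), F_s(\bar m) - F_{s'}(\bar m) \big\rangle \geq 2(2r+1) - \varepsilon - 2(C+\varepsilon). $$
Lemma~\ref{iterated} now gives $2(2r+1) - 2C - 3\varepsilon < \varepsilon$. As $\varepsilon$ was arbitrary, $C \geq 2r+1$.
\end{proof}

\end{document}
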